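\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{maintheorem}{Main theorem}
\newtheorem*{introA}{Corollary~\ref{cor:akbulut}}
\newtheorem*{introB}{Corollary~\ref{cor:AK}}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ctop}{\mathcal{C}_{\operatorname{top}}}
\newcommand{\Chat}{\widehat{\mathcal{C}}}
\newcommand{\Chattop}{\widehat{\mathcal{C}}_{\operatorname{top}}}
\newcommand{\Shattop}{\widehat{\mathcal{S}}_{\operatorname{top}}}
\numberwithin{equation}{section}

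\begin{document}
\title[Satellite operators as proper self-embeddings]{Satellite operators as proper self-embeddings\\ of topological knot concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Davis and Ray showed that the action of strong winding number one patterns on knot concordance is the restriction of a group action on knots in homology spheres. In the topological category it has remained possible that this enlargement adds no new classes, and that every such pattern acts by a connected sum. We rule out both possibilities. Knots in homology spheres, modulo topological homology concordance and knots in $S^3$, form a group of infinite rank. The Mazur pattern is not surjective on topological concordance. There is a bijective satellite operator whose action differs from every connected sum, and it yields two knots with the same zero surgery which are not topologically concordant. These results follow from a new obstruction: certain arcs of irreducible $SU(2)$ representations of a knot group extend over the exterior of every locally flat concordance.
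\end{abstract}

\maketitle

\section{Introduction}

A \emph{pattern} is a knot $P$ in a solid torus $V$. Tying $V$ into a knot $K\subseteq S^3$ carries $P$ to the \emph{satellite knot} $P(K)$. The construction respects concordance, and so $P$ defines a function on the topological concordance group $\Ctop$, which consists of knots modulo locally flat annuli in $S^3\times[0,1]$. The simplest examples are the \emph{connected sum operators} $K\mapsto K\# J$. A pattern of winding number $\pm1$ has \emph{strong winding number $\pm1$} if the meridian of $V$ normally generates the group of $P(U)$, where $U$ is the unknot. An example is the Mazur pattern $Q$, for which $Q(U)=U$.

We will also consider knots in integer homology spheres. Two such knots are \emph{homology concordant}, written $K\sim J$, if they cobound a locally flat annulus in a topological integer homology cobordism. The classes form a group $\Chat$ under connected sum. Requiring the fundamental group of the cobordism to be normally generated by that of either end gives a finer relation, with set of classes $\Chattop$. Our starting point is the topological case of the main theorem of Davis and Ray.

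\begin{theorem}[\cite{DR}]\label{thm:DR}
The natural map $\Psi:\Ctop\to\Chattop$ is injective, and a group $\Shattop$ of homology cylinders acts on $\Chattop$. The exterior $E(P)$ of a pattern of strong winding number $\pm1$ is an element of $\Shattop$, and $E(P)\circ\Psi=\Psi\circ P$.
\end{theorem}

In particular these patterns are injective on $\Ctop$, as first shown in \cite{CDR}. Davis and Ray went on to consider whether $\Psi$ is surjective, whether every such $P$ is surjective, and whether their bijective operators act as connected sums. The first two questions go back to Matsumoto and Akbulut \cite[Problems 1.31 and 1.45]{Kirby}.

In the smooth category all three answers are now known to be negative. Levine proved that $Q$ is not surjective, and answered Matsumoto's question as a consequence \cite{Lev}. Following Hom, Levine and Lidman \cite{HLL}, Zhou showed that the smooth analogue of the cokernel of $\Psi$ has infinite rank \cite{Zhou}. Miller and Piccirillo found bijective operators which do not act by connected sum \cite{MP}.

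These proofs use Heegaard Floer homology and do not apply to locally flat concordances, for which the evidence has pointed the other way. Davis proved that $\Psi$ and all winding number $\pm1$ operators become bijective modulo each term of the solvable filtration, and conjectured that every class in $\Chat$ contains a knot in $S^3$ \cite{Dav}. Manchester showed that Casson--Gordon invariants and metabelian $\rho$--invariants do not distinguish $Q$ from the identity \cite{Man}. We strengthen Theorem~\ref{thm:DR} by answering all three questions in the topological category.

\begin{maintheorem}[See Theorems~\ref{thm:mazur}, \ref{thm:bijective} and \ref{thm:rank}]
The action in Theorem~\ref{thm:DR} has the following properties.
\begin{itemize}
\item[(a)] The image of $\Psi$ is not invariant. For one of the two trefoils $T$, the knot $E(Q)^{-1}(T)$ is not homology concordant to any knot in $S^3$. Thus $Q:\Ctop\to\Ctop$ is injective but not surjective.
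\item[(b)] There is a pattern of strong winding number one which acts on $\Ctop$ by a bijection not of the form $K\mapsto K\# J$.
\item[(c)] The quotient of $\Chat$ by the image of $\Ctop$ has infinite rank.
\end{itemize}
\end{maintheorem}

Part (c) disproves the conjecture of Davis, along with the topological case of \cite[Conjecture 4.2]{DR}. Part (a) gives a negative answer to a question of Ray recorded in \cite{Man}. It also proves the topological case of Akbulut's conjecture \cite[Conjecture 4.1]{DR}, as follows.

\begin{introA}
There is a pattern $P$ of strong winding number one such that for no knot $K\subseteq S^3$ does $P(K)$ bound a locally flat disk in a topological integer homology ball.
\end{introA}

Knots with the same zero surgery need not be smoothly concordant \cite{Yas,MP}. The topological form of this problem of Akbulut and Kirby appears as \cite[Conjecture 1.15]{MP}. Kegel and Motegi recently treated every nonzero integer surgery coefficient \cite{KM}. The pattern in part (b) settles the case of zero.

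\begin{introB}
There are two knots in $S^3$ whose zero surgeries are orientation-preservingly diffeomorphic, and which are not topologically concordant, however they are oriented.
\end{introB}

The main theorem rests on Theorem~\ref{thm:extension}, which we call the \emph{extension theorem}. Frohman and Klassen showed that a simple root of the Alexander polynomial on the unit circle gives rise to an arc of irreducible $SU(2)$ representations \cite{FK}. We prove that this arc extends over the exterior of any locally flat homology concordance, and that so does the first arc to branch off it in a satellite, under a nondegeneracy assumption.

For smooth concordances, extension results of this kind were obtained from singular instantons by Daemi and Scaduto \cite{DS} and by Imori \cite{Imo}. Our proof is finite-dimensional and relies on Poincar\'e duality in place of a smooth structure. It is a degree argument in the manner of Gerstenhaber and Rothaus \cite{GR}. There are more equations than unknowns, but the equations satisfy a quadratic inequality which allows us to discard the excess. The idea of discarding equations along a maximal definite subspace comes from the virtual classes of Borisov and Joyce \cite{BJ}.

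\subsection*{Outline}
Section~\ref{sec:background} sets up notation and proves the extension theorem. Parts (a) and (b) of the main theorem are proved in Section~\ref{sec:surj}, and part (c) in Section~\ref{sec:S3}.

\subsection*{Remark}
Levine's smooth theorem also holds for rational homology concordance. Our degree is only defined modulo two, and we do not obtain the rational version in the topological category.

\section{Background and proof of the extension theorem}\label{sec:background}

\subsection{Generalized satellite operators}
For a knot $K$ in a homology sphere, $E(K)$ denotes its exterior, with meridian $m$ and longitude $\ell$. Locally flat surfaces have normal bundles \cite[Section 9.3]{FQ}. A homology concordance from $K$ to $J$ therefore has an exterior $W$. This is a compact oriented topological 4--manifold whose boundary is $E(K)\cup -E(J)$, with meridians and longitudes identified, and
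\[H_*(W,E(K))=H_*(W,E(J))=0.\]

By a \emph{generalized satellite operator} we mean a compact oriented 3--manifold $S$ bounded by two parametrized tori, whose inclusions induce the same isomorphism on homology. Gluing $E(K)$ to one of the tori gives the exterior of a knot $S(K)$. Gluing $S\times[0,1]$ to $W$ shows that $K\sim J$ implies $S(K)\sim S(J)$. The inverse $S^{-1}$ is $-S$ with the roles of the tori exchanged \cite[Section 2]{DR}.

Relative to either torus, $S$ is homotopy equivalent to a complex with only 1--cells and 2--cells, equal in number. Let $\Delta_S(t_1,t_2)$ be the determinant of the boundary matrix over $\Z[H_1(S)]$, where $t_1=[m]$ and $t_2=[\ell]$. For a link exterior such as $E(P)$, this is the Alexander polynomial of the link \cite{Mil}. The same construction for $E(K)$ relative to a meridian gives $\Delta_K$, and $\Delta_{S(K)}(t)=\Delta_K(t)\Delta_S(t,1)$ up to units.

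\subsection{Representations}
All representations take values in the group $G=SU(2)$ of unit quaternions. Its Lie algebra is $\g=\R i\oplus\CC j$, and $e^{i\alpha}\in U(1)$ acts on $\CC j$ by $e^{2i\alpha}$. Cohomology has coefficients in $\g$, twisted by the representation under discussion, unless others are displayed, and $h^k=\dim_\R H^k$. A non-central representation of a torus group is conjugate into $U(1)$, and then the cohomology of the torus with coefficients in $\CC j$ vanishes.

Fix a knot $K$, and write $E=E(K)$ and $\Theta=\partial E$. When $K$ is given as a satellite $S(K')$, write $E=E'\cup_{\Theta'}S$. A representation may then be \emph{bent}, by conjugating its restriction to $E'$ by an element commuting with the image of $\pi_1(\Theta')$.

\begin{definition}
A representation of $\pi_1(E)$ is \emph{regular} if it is non-central on $\Theta$ and either
\begin{itemize}
\item[(R1)] $h^1(E)=1$, or
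\item[(R2)] $h^1(E)=2$, and it is non-central on $\Theta'$ and non-abelian on both $E'$ and $S$.
\end{itemize}
\end{definition}

\begin{definition}\label{def:bif}
Let $\rho^a$, for $a$ near $0\in\R$, be a smooth arc of representations of $\pi_1(E)$ which are non-central on $\Theta$. Suppose that $\rho^a(m)=e^{i\alpha(a)}$ and $\rho^a(\ell)=e^{i\beta(a)}$, where $(\alpha',\beta')\neq(0,0)$. We consider two kinds of arcs.
\begin{enumerate}
\item Each $\rho^a$ takes values in $U(1)$. Put $D(a)=\Delta_K(e^{2i\alpha})$. When discussing this kind we let $S$ stand for $E$, and take $E'$ and $\Theta'$ to be empty.
\item Each $\rho^a$ takes values in $U(1)$ on $S$, and is non-abelian on $E'$ with $h^1(E')=1$. Put $D(a)=\Delta_S(e^{2i\alpha},e^{2i\beta})$.
\end{enumerate}
If $D$ has a simple zero at $0$, we call $\rho^0$ a \emph{simple bifurcation point} of the first or second kind, and we call the arc its \emph{old branch}.
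\end{definition}

Along an arc of either kind,
\begin{equation}\label{eq:H1}
H^1(E)=\R\oplus H^1(S;\CC j),
\end{equation}
where the first summand is tangent to the arc. For the second kind this follows from the exact sequence of $(E,E')$, since $H^*(E,E')=H^*(S,\Theta')=H^*(S;\CC j)$. The latter groups are computed by a square matrix with determinant $D(a)$. Thus $\rho^a$ is regular when $D(a)\neq0$.

At a simple zero the matrix has Smith normal form $\operatorname{diag}(1,\dots,1,a)$. Hence $H^1(S;\CC j)\cong\CC$ at $\rho^0$, and no nonzero class lifts to a cocycle modulo $a^2$. That is, if $b_a$ is a smooth family of $\CC j$--valued 1--cochains on $S$, and $b_0$ is a cocycle which is not exact, then
\begin{equation}\label{eq:bockstein}
|d_{\rho^a}b_a|\asymp|a|.
\end{equation}
Here $\asymp$ means that each side is bounded by a constant multiple of the other.

\begin{theorem}[Extension theorem]\label{thm:extension}
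Let $\rho_r$, $r\in[0,1]$, be a continuous path of representations of $\pi_1(E(K))$ with the following properties.
\begin{itemize}
\item[(i)] $\rho_0$ is a simple bifurcation point of the first kind.
\item[(ii)] For $r>0$, $\rho_r$ is non-abelian. It is also regular, with at most one exception $r_1\in(0,1)$.
\item[(iii)] If there is an exception, then $\rho_{r_1}$ is a simple bifurcation point of the second kind. The path arrives there along one half of the old branch, and leaves through representations which are non-abelian on $S$.
\end{itemize}
Then each $\rho_r$ extends over the exterior of any homology concordance from $K$ to a knot $J$. In particular $\pi_1(E(J))$ has a representation which agrees with $\rho_r$ on $m$ and $\ell$.
\end{theorem}

The proof occupies the rest of this section.

\subsection{Connections on simplicial complexes}\label{sec:lattice}
A \emph{connection} $g$ on a finite simplicial complex $N$ assigns an element $g_{uv}=g_{vu}^{-1}\in G$ to each oriented edge. A \emph{gauge transformation} $(\gamma_v)$ replaces $g_{uv}$ by $\gamma_ug_{uv}\gamma_v^{-1}$.

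Order the vertices, and let $C^k(N)$ be the Euclidean space of $\g$--valued functions on $k$--simplices. Define $d=d_g$ by the usual coboundary formula, with the value on the zeroth face of $v_0\dots v_{k+1}$ conjugated by $g_{v_0v_1}$. We identify a tangent vector $\dot g$ with the 1--cochain $\dot gg^{-1}$. The \emph{curvature} $s=s(g)\in C^2(N)$ is
\[s(uvw)=\log(g_{uv}g_{vw}g_{wu}).\]
We only use connections with small curvature, and call $g$ \emph{flat} if $s=0$. At a flat connection $d_g$ is the derivative of $s$, and it computes the cohomology twisted by the holonomy.

On any one simplex, a gauge transformation makes $g$ trivial on the edges at the first vertex. Then $g_{uv}=\exp\epsilon_{uv}$ with $\epsilon=O(|s|)$, and $s$ is the untwisted coboundary of $\epsilon$ up to $O(|s|^2)$. In particular,
\begin{equation}\label{eq:bianchi}
d_gs(g)=O(|s|^2).
\end{equation}
For a cochain $c$, let $\omega_g(c)$ be its Whitney form \cite{Whi}, computed on each simplex in this gauge. For example, in barycentric coordinates $\omega(\epsilon)=\sum_{u,v}\epsilon_{uv}t_u\,dt_v$. When $g$ is flat these forms fit together, and $\omega_g$ is a chain map inducing the de Rham isomorphism with twisted coefficients.

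We turn $g$ into a connection in the usual sense by a form of the standard construction of almost flat bundles (compare \cite{CGM}). At a point $t$ of a simplex, consider the operator
\[(\Lambda\xi)_u=\sum_v t_vg_{uv}\xi_v\]
on vectors of quaternions indexed by the vertices, where $g_{uu}=1$. It is close to an idempotent of rank one. So it has a unique invariant quaternionic line close to the image of that idempotent, depending smoothly on $t$ and $g$. For a section $\xi$ of this line with $\sum t_v|\xi_v|^2=1$, put
\[A=\operatorname{Im}\sum_v t_v\overline{\xi_v}\,d\xi_v,\]
where $d$ differentiates in both $t$ and $g$. This transforms as a connection form when $\xi$ is multiplied on the right by a unit quaternion. The construction is compatible with faces and with gauge transformations. It therefore defines a $G$--bundle with a piecewise smooth connection over the product of $N$ and the space of nearly flat connections.

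Let $F$ be its curvature. When $g=\exp\epsilon$ we have $\xi_u=1+\sum_vt_v\epsilon_{uv}+O(|\epsilon|^2)$. As $\epsilon$ is antisymmetric, $A=\omega(\epsilon)$ up to terms of the form $O(|\epsilon|^2)dt$ and $O(|\epsilon|)d\epsilon$. Consequently, on $N\times\{g\}$,
\begin{equation}\label{eq:F}
F=\omega_g(s)+O(|s|^2),\qquad \iota_bF=\omega_g(b)+O(|s||b|),
\end{equation}
for any tangent vector $b$ at $g$. The 4--form $\langle F\wedge F\rangle$ is closed.

\subsection{Stable paths of flat connections}
Triangulate $E$ so that $\Theta$ and $\Theta'$ are full subcomplexes. Choose real 1--cocycles $m^*,\ell^*$ on $\Theta$ dual to $m,\ell$. Let $\A$ be the manifold of nearly flat connections $g$ on $E$, together with a point $p=p(g)=(\alpha,\beta)\in\R^2$ such that
\[g|_\Theta=\exp i(\alpha m^*+\beta\ell^*).\]
Let $\G$ be the compact connected group of gauge transformations which equal a constant element of $U(1)$ on $\Theta$. It acts on $\A$ preserving $p$ and $|s|$.

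Integrating $\langle F\wedge F\rangle$ over $E$ gives a $\G$--invariant 1--form $\theta$ on $\A$. By \eqref{eq:F},
\begin{equation}\label{eq:theta}
\theta_g(b)=2\int_E\langle\omega_g(b)\wedge\omega_g(s)\rangle+O(|s|^2|b|).
\end{equation}
By Stokes' theorem $d\theta$ is an integral over $\Theta$, and so it is pulled back by $p$. Choose a 1--form $\tau$ on $\R^2$ such that $\theta-p^*\tau$ is closed. We write $f$ for a local primitive of $\theta-p^*\tau$; this is a Chern--Simons function. Reversing the orientation of $E$ changes the signs of $\theta$, $\tau$ and $f$.

Let $y\in\A$ be flat, with holonomy which is regular or a simple bifurcation point. Let $\Gamma(y)$ be the $\G$--orbit of $y$, enlarged in case (R2) to include all bendings. This is a compact connected submanifold on which $p$ is constant and $\theta$ vanishes. Hence $f$ is defined and $\G$--invariant on a neighborhood of $\Gamma(y)$, and it is constant on $\Gamma(y)$.

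\begin{definition}
A family of such flat connections is \emph{stable at} a member $y$ if there is a constant $C$ with the following property. For all members $y_*$ near $y$, and all $g\in\A$ in a fixed neighborhood of $\Gamma(y)$ with $p(g)=p(y_*)$,
\begin{itemize}
\item[(S1)] $f(g)-f(y_*)\leq C|s(g)|^2$, and
\item[(S2)] if $g$ is flat then $g\in\Gamma(y_*)$.
\end{itemize}
A continuous path $y_r$ is \emph{stable} if $\Gamma(y_r)$ varies continuously and, for each $r_0$, the part of the path with $r$ near $r_0$ is stable at $y_{r_0}$.
\end{definition}

\begin{lemma}\label{lem:regular}
A path of regular flat connections is stable for both orientations of $E$.
\end{lemma}

\begin{proof}
The type, (R1) or (R2), is locally constant. Indeed $h^1$ is upper semicontinuous, while the remaining conditions in (R2) are open. Those conditions force $h^1\geq2$, since bending gives a nonzero class vanishing on $\Theta$, and $H^1(E)\to H^1(\Theta)$ has rank one by duality. So $\Gamma(y_r)$ varies continuously.

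Since $\chi(E)=0$, duality gives $h^1(E,\Theta)=h^1(E)-h^0(E)$. This is $0$ for an abelian regular representation, $1$ in the other cases of (R1), and $2$ in case (R2). These are also the dimensions of $\Gamma(y_r)$ modulo gauge transformations trivial on $\Theta$. Thus the tangent spaces of $\Gamma(y_r)$ are the full cocycle spaces $Z^1(E,\Theta)$, and they have constant dimension.

Given $g$ with $p(g)=p(y_r)$, write $g=\exp(b)g'$, where $g'$ is a nearest point of $\Gamma(y_r)$. Then $b\in C^1(E,\Theta)$ is orthogonal to the cocycles and $s(g)=d_{g'}b+O(|b|^2)$. As $d_{g'}$ has constant rank, $|b|=O(|s|)$ locally uniformly in $r$. This gives (S2). Since $\theta$ vanishes at $g'$, we have $f(g)-f(g')=O(|b|^2)$, which gives (S1).
\end{proof}

For the first kind of bifurcation, the existence of the new branch below is the theorem of \cite{FK}.

\begin{lemma}\label{lem:bif}
Let $y\in\A$ be a simple bifurcation point.
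\begin{itemize}
\item[(a)] Up to $\G$ and bending, the flat connections near $y$ form the old branch together with one further arc starting at $y$, the \emph{new branch}. Away from $y$, the new branch is regular and non-abelian on $S$. The images of the two branches under $p$ meet transversely at $p(y)$.
\item[(b)] The union of the new branch with one of the two halves of the old branch is stable at $y$. For the opposite orientation of $E$, the same holds with the other half.
\end{itemize}
\end{lemma}

\begin{proof}
We first reduce to three variables. Let $\A'\subseteq\A$ consist of the connections which are flat and $U(1)$--valued on $\Theta'$, and let $\G'\subseteq\G$ consist of the transformations which are $U(1)$--valued there. Conjugating every edge of $S$ by the same element of $U(1)$ defines a circle action on $\A'$. It preserves $p$ and $\theta$, and on flat connections it is bending, up to $\G$. Represent the old branch by fixed points $y^a$ of this action, with $y^0=y$.

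Since the cohomology of $\partial S$ with coefficients in $\CC j$ vanishes, any 1--cochain on $E$ which is closed on $\partial S$ differs from an element of $T_y\A'$ by a coboundary. For the same reason, a coboundary lying in $T_y\A'$ is tangent to $\G'y$. So the cocycles in $T_y\A'$, modulo $T_y(\G'y)$, form $H^1(E)=\R\oplus\CC$.

Choose a circle-invariant slice $\Sigma\subseteq\A'$ to the orbit $\G'y$, containing the $y^a$. Let $\Pi$ be orthogonal projection onto $d_y(T_y\A')$, and set
\[\B=\{g\in\Sigma:\Pi s(g)=0\}.\]
By the implicit function theorem, near $y$ this is an invariant 3--manifold with tangent space $H^1(E)$. It has coordinates $(a,z)\in\R\times\CC$ in which the circle rotates $z$ and $(a,0)$ is $y^a$.

Any $g\in\A$ near $y$ lies within $O(|s(g)|)$ of $\B$ after a gauge transformation. To see this, note that the flat connections on $\Theta'$ near $y$ form a manifold tangent to the space of all cocycles. So a change of size $O(|s|)$ makes $g$ flat on $\Theta'$. A gauge transformation then moves it into $\Sigma$, and a further change of size $O(|s|)$ moves it into $\B$.

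Put $v=|z|^2$. Smooth invariant functions on $\B$ are smooth functions of $(a,v)$ for $v\geq0$ \cite{Whi43}. This applies to $p$ and $f$, so on $\B$ we may write $\theta=\theta_1da+\theta_2dv$, where the $\theta_i$ are smooth in $(a,v)$. We claim that on $\B$, near $y$,
\begin{equation}\label{eq:comparable}
|s|\asymp|z||\theta_2|.
\end{equation}
The right side is $O(|s|)$ by \eqref{eq:theta}. Suppose the other bound fails along a sequence tending to $y$, and let $c$ be a limit point of $s/|s|$. Then $c$ vanishes on $\partial S$, satisfies $\Pi c=0$, and is a cocycle by \eqref{eq:bianchi}. By \eqref{eq:theta}, it pairs trivially with the summand $\CC$ of $H^1(E)$, which is the image of $H^1(E,\Theta)$. By duality $c=d_yb$ for some $b\in C^1(E)$. As $b$ is closed on $\partial S$, we may take $b\in T_y\A'$. Then $c=\Pi c=0$, although $|c|=1$. This proves the claim.

Let $b_a$ be the tangent vector to $\B$ at $y^a$ in the direction of real $z$. By equivariance it is a $\CC j$--valued cochain supported on $S$. Divide \eqref{eq:comparable} by $|z|$, let $z\to0$, and apply \eqref{eq:bockstein}. This gives $|\theta_2(a,0)|\asymp|a|$. Thus $\theta_2=0$ and $\partial_a\theta_2\neq0$ at the origin.

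By \eqref{eq:comparable}, the flat locus in $\B$ consists of $\{v=0\}$ and the transverse arc $\{\theta_2=0\}$. The latter is the new branch. The function $\theta_1$ vanishes on both branches, so its differential vanishes at the origin. Therefore $d\theta=\partial_a\theta_2\,da\wedge dv\neq0$ there. Since $d\theta$ is pulled back by $p$, the map $(a,v)\mapsto p$ has invertible derivative at the origin.

This proves the transversality in (a). A nearby representation which is abelian on $S$ has $p$ on the image of the old branch; for the second kind this is because $h^1(E')=1$. So the new branch is non-abelian on $S$.

Now let $y_*\in\B$ be flat, with coordinates $(a_*,v_*)$, and let $g$ be near $\Gamma(y)$ with $p(g)=p(y_*)$. Write $s=s(g)$. After a gauge transformation, $g$ is within $O(|s|)$ of some $g'\in\B$, with coordinates $(a,v)$. Comparing values of $p$ gives
\begin{equation}\label{eq:close}
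|a-a_*|+|v-v_*|=O(|s|),
\end{equation}
uniformly in $y_*$. In particular, if $g$ is flat then it is obtained from $y_*$ by the circle action and $\G$.

For fixed $v_*>0$, \eqref{eq:close} shows that $g$ is within $O(|s|)$ of the manifold swept out from $y_*$ by these actions. Hence every element of $Z^1(E,\Theta)$ at $y_*$ is tangent to that manifold. So $h^1(E)=h^1(E,\Theta)$ is $1$ for the first kind and $2$ for the second. Thus $y_*$ is regular and the manifold is $\Gamma(y_*)$. We have proved (a) and (S2).

For (S1), join $y_*$ to $g'$ by a path in $\B$ lying over a straight segment in the $(a,v)$--plane, and then join $g'$ to $g$ by a path of length $O(|s|)$. Under $p$ this becomes a loop of length $O(|s|)$, on which $\tau$ has integral $O(|s|^2)$. On the second part of the path, $\theta=O(|s|)$. Since $\theta_1(a_*,v_*)=0$, we obtain
\[f(g)-f(y_*)=\theta_2(a_*,v_*)(v-v_*)+O(|s|^2).\]
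The first term vanishes on the new branch. On the old branch it equals $\theta_2(a_*,0)v$, with $v\geq0$. This is nonpositive on one half of the old branch and nonnegative on the other, which proves (b).
\end{proof}

\subsection{Counting extensions}
Let $W$ be the exterior of a homology concordance from $K$ to $J$, and let $X=W\cup_{E(J)}-W$. Its boundary $M$ is the union along $\Theta$ of two copies $E_0$ and $E_1$ of $E$, and $H_*(X,E_i;\Z)=0$. Given either orientation of $E$, we orient $X$ so that $M=E_0\cup-E_1$. Every representation $\pi_1(E_1)\to U(1)$ has a unique extension $\pi_1(X)\to U(1)$.

\begin{proposition}\label{prop:degree}
Let $y_r$, $r\in[0,1]$, be a stable path. Suppose that $y_0$ is $U(1)$--valued, and that $H^*(X,E_1)=0$ for its abelian extension. Then the holonomy of each $y_r$ extends from $E_1$ over $X$.
\end{proposition}

\begin{proof}
A compact topological manifold has the homotopy type of a finite complex \cite{KS}. So we may choose a finite simplicial complex $N\supseteq M$ which is homotopy equivalent to $X$ relative to $M$. It satisfies Poincar\'e--Lefschetz duality with local coefficients. We write $\int_X$ for integration over a simplicial fundamental cycle of $(N,M)$.

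\emph{Step 1: a quadratic inequality.}
Choose a forest which joins each vertex outside $E_1$ to $E_1$ by a unique path. Consider pairs $(r,g)$, where $g$ is a connection on $N$ equal to $y_r$ on $E_1$ and trivial on the forest. They form a space $[0,1]\times G^n$, with
\[3n=\dim C^1(N,E_1)-\dim C^0(N,E_1).\]
Let $R$ be the set of pairs for which $g$ is flat and $g|_{E_0}\in\Gamma(y_r)$. It is compact, and by (S2) it is open in the set of flat pairs.

For any nearly flat connection on $N$ whose restrictions to the $E_i$ lie in $\A$, put $\mathcal E(g)=\int_X\langle F\wedge F\rangle$. Near a point of $R$,
\begin{equation}\label{eq:energy}
\mathcal E(g)=f(g|_{E_0})-f(g|_{E_1}).
\end{equation}
Indeed, both sides vanish at that point. They have the same differential by Stokes' theorem, because the two terms $p^*\tau$ cancel.

By compactness, (S1) holds with a single constant $C$ along the path. Define a quadratic form on $C^2(N,E_1)$ by
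\[q_g(c)=\int_X\langle\omega_g(c)\wedge\omega_g(c)\rangle-C\,\bigl|c|_{E_0}\bigr|^2.\]
By \eqref{eq:F}, \eqref{eq:energy} and (S1), near $R$ we have
\begin{equation}\label{eq:key}
q_g(s(g))\leq O(|s(g)|^3).
\end{equation}
This does not require $g$ to be trivial on the forest. Applying it to $\exp(tb)g$ as $t\to0$ shows that, at points of $R$,
\begin{equation}\label{eq:exact}
q_g(db)\leq0\quad\text{for all }b\in C^1(N,E_1).
\end{equation}

\emph{Step 2: an index computation.}
At a point of $R$, let $Z\subseteq C^2(N,E_1)$ be the space of cocycles, and define
\[\nu=\operatorname{codim}Z+n_+(q_g|_Z),\]
where $n_+$ is the largest dimension of a positive definite subspace. For any $L$, the form
\[\widehat q_g(c)=q_g(c)+L|d_gc|^2\]
has $n_+(\widehat q_g)\leq\nu$. Equality holds for large $L$, since $\widehat q_g$ is then positive definite on the sum of $Z^\perp$ and a maximal positive subspace of $Z$. Positive definiteness is an open condition, so $\nu$ is lower semicontinuous on $R$. We will show that it is locally constant.

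The images of $H^1(E_0)$ and $H^1(E_1)$ in $H^1(\Theta)$ agree, since conjugation and bending act trivially on the cohomology of $\Theta$ and $\Theta'$. Hence $H^1(M)\to H^1(E_i)$ is onto, and $H^2(M,E_i)\to H^2(M)$ is injective.

Let $b^\pm$ be the positive and negative indices of the cup product form on $H^2(N,M)$, and let $k$ be the rank of $Z\to H^2(M,E_1)$. We claim that
\begin{equation}\label{eq:index}
n_+(q_g|_Z)=b^++k.
\end{equation}
The kernel of $Z\to H^2(M,E_1)$ is $Z^2(N,M)+dC^1(N,E_1)$. The two summands are $q_g$--orthogonal by Stokes' theorem. By \eqref{eq:exact} the kernel has positive index $b^+$, so $n_+(q_g|_Z)\leq b^++k$.

For the reverse inequality, let $I\subseteq Z^2(N,M)$ consist of the $db$ with $b\in C^1(N)$ closed on $M$. For $c\in Z$, the pairing $q_g(db,c)$ is the cup product of $[b|_M]$ and $[c|_M]$ on $M$. So $I$ is orthogonal to $Z^2(N,M)$, and in particular isotropic. By duality on $M$ and the injectivity noted above, its pairing with $Z$ has rank $k$. The orthogonal complement in $Z$ of a maximal positive subspace of $Z^2(N,M)$ therefore contains $k$ orthogonal hyperbolic planes. This proves \eqref{eq:index}.

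Write $\delta=h^1-h^0$. The cohomology of $(N,E_1)$ vanishes above degree three, so $\operatorname{codim}Z$ is a constant minus $h^3(N,E_1)$. Consider the exact sequence
\[Z\to H^2(M,E_1)\to H^3(N,M)\to H^3(N,E_1)\to H^3(M,E_1)\to H^4(N,M)\to0.\]
With duality for $E_0$ and $N$, it gives $k-h^3(N,E_1)=\delta(E_0)-\delta(N)$. Thus
\[\nu=\text{constant}+b^++\delta(E_0)-\delta(N).\]

Now exchange the roles of $E_0$ and $E_1$, and reverse the orientation of $X$. The analogue of \eqref{eq:exact} holds at each point of $R$, by \eqref{eq:energy} and (S1), because $f(g|_{E_0})=f(y_r)$ there. We obtain a second lower semicontinuous function on $R$,
\[\nu'=\text{constant}+b^-+\delta(E_1)-\delta(N).\]
The number $b^++b^-$ is the rank of $H^2(N,M)\to H^2(N)$. The exact sequence of $(N,M)$, duality and $\chi(N)=0$ give
\[b^++b^-=2\delta(N)-\delta(M).\]
Since $H^1(M)\to H^1(E_1)$ is onto, the exact sequence of $(M,E_1)$ gives
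\[\delta(M)=\delta(E_1)+h^1(E_0,\Theta)=\delta(E_1)+\delta(E_0).\]
So $\nu+\nu'$ is constant. As both terms are lower semicontinuous, both are locally constant.

\emph{Step 3: discarding equations.}
Let $g^{\mathrm{ab}}$ be the $U(1)$--valued flat extension of $y_0$ which is trivial on the forest. Then $(0,g^{\mathrm{ab}})\in R$. At this point $H^*(N,E_1)=0$, so $Z$ consists of coboundaries and has dimension $3n$. By \eqref{eq:exact}, $\nu=\dim C^2(N,E_1)-3n$ there. Let $R'$ be the open and closed subset of $R$ on which $\nu$ takes this value.

By compactness, we may fix $L$ so that $\widehat q_g$ has exactly $\nu$ positive eigenvalues throughout $R'$. They exceed some $2\varepsilon>0$. On a neighborhood of $R'$, the eigenspaces with eigenvalue greater than $\varepsilon$ therefore form a vector bundle $\mathcal P$ of rank $\nu$. The curvature defines a section $\overline s$ of the bundle $C^2(N,E_1)/\mathcal P$, which has rank $3n$.

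If $\overline s(g)=0$, then \eqref{eq:bianchi} and \eqref{eq:key} give
\[\varepsilon|s(g)|^2\leq\widehat q_g(s(g))\leq O(|s(g)|^3).\]
Close to $R'$, this forces $s(g)=0$. So on a small neighborhood of $R'$, the zero set of $\overline s$ is exactly the compact set $R'$. For each $r$ we thus have a section of a bundle of rank $3n$ over a $3n$--manifold, with compact zero set. Its Euler number modulo two, that is, the parity of the number of zeros of a small generic perturbation, is independent of $r$.

\emph{Step 4: the count.}
At $r=0$, the group $U(1)/\{\pm1\}$ acts by conjugation on all of this data. The only fixed zero is $g^{\mathrm{ab}}$. The derivative of $\overline s$ there sends $b$ to the class of $db$. It is injective, since $H^1(N,E_1)=0$ and, by \eqref{eq:exact}, $\mathcal P$ contains no nonzero coboundary. So this zero is nondegenerate and contributes one.

The other zeros form a compact set near which the action is free. There $\overline s$ descends to a section of a bundle of rank $3n$ over a manifold of dimension $3n-1$, and a small perturbation removes all of its zeros. Hence the Euler number is odd, and $R'$ contains a point over every $r$.
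\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
The $\rho_r$ are non-central on $\Theta$, so up to conjugacy they are the holonomies of a continuous path of flat connections in $\A$. If there is an exceptional value $r_1$, use Lemma~\ref{lem:bif}(b) to orient $E$ so that the path is stable there. Otherwise, orient $E$ arbitrarily.

By Lemma~\ref{lem:bif}(a), the path leaves $\rho_0$ along the new branch. Extend it backwards by a short arc of abelian representations, using the half of the old branch given by Lemma~\ref{lem:bif}(b) for this orientation. By Lemmas~\ref{lem:regular} and \ref{lem:bif}, the extended path is stable.

Since $H_*(X,E_1;\Z)=0$, the groups $H^*(X,E_1)$ vanish for all but finitely many representations into $U(1)$. Choose the new starting point outside this finite set. Proposition~\ref{prop:degree} then extends each $\rho_r$ over $X$, and hence over the copy of $W$ containing $E_1$.
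\end{proof}

\section{Surjective and non-surjective satellite operators}\label{sec:surj}

We need the following facts about torus knots \cite{Kla}. Let $n\geq3$ be odd. For one handedness of the $(2,n)$ torus knot, which we denote by $T_n$, every non-abelian representation satisfies
\begin{equation}\label{eq:torus}
\ell=-m^{2n}.
\end{equation}
For the mirror image, $\ell$ is replaced by $\ell^{-1}$. Here and below we use the same letter for a curve and for its image in $G$. There is a smooth arc of non-abelian representations with $m=e^{i\alpha}$, for $\pi/2n<\alpha<\pi-\pi/2n$, along which $h^1=1$. We call it the \emph{standard arc}. It tends to an abelian representation as $\alpha\to\pi/2n$. The roots of $\Delta_{T_n}(t)=(t^n+1)/(t+1)$ are simple, and those closest to $1$ are $e^{\pm i\pi/n}$.

For any generalized satellite operator $S$, the standard arc extends over $E(S(T_n))$ by representations which are abelian on $S$. The result is an arc of the second kind in Definition~\ref{def:bif}.

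\subsection{The Mazur pattern}
Up to mirroring and orientations, $E(Q)$ is the exterior of the two-bridge link $\mathfrak b(14,5)=\mathfrak b(14,3)$; see \cite[Section 4]{PX}. The components of this link can be interchanged. The standard presentation of its group \cite[Chapter 12]{BZ} is
\[\langle a,b\mid aw=wa\rangle,\qquad w=(ba)^2b^{-1}(ba)^{-2}(ab)^2.\]
The generators are meridians. The corresponding longitudes are $\ell_a=wa^{-2}$ and $\ell_b=w'b^{-2}$, where $w'$ is $w$ with $a$ and $b$ exchanged. We let $a$ be the meridian of $Q$. Then $\ell_b$ is the meridian of $V$ and $b$ is its longitude, up to orientation.

The Fox derivative $\partial w/\partial b$ gives the Alexander polynomial
\[t_1+t_1^{-1}+t_2+t_2^{-1}-t_1t_2-(t_1t_2)^{-1}-1.\]
At $(t_1,t_2)=(e^{2i\alpha},e^{2i\beta})$, it equals
\begin{equation}\label{eq:alex}
1+8\sin\alpha\sin\beta\cos(\alpha+\beta).
\end{equation}

For $a,b\in G$, let $x,y,z$ be the traces of $a,b,ab$, and define
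\begin{align*}
\kappa&=x^2+y^2+z^2-xyz-4, & \sigma&=(1-z^2)y+xz,\\
\phi&=1+xyz-2z^2+z^2(1-z^2)\kappa, & \zeta&=z^3-3z+z^{-1}.
\end{align*}
Recall that a real triple $(x,y,z)$ with $|x|<2$ comes from a pair in $G$ exactly when $\kappa\leq0$. The pair is unique up to conjugacy, and it commutes exactly when $\kappa=0$. For $a=e^{i\alpha}$ and $b=e^{i\beta}$, the value of $\phi$ is \eqref{eq:alex}.

\begin{lemma}\label{lem:trace}
Suppose that $a=e^{i\alpha}\neq\pm1$ and $-1<z<0$.
\begin{itemize}
\item[(a)] If $ab\neq ba$, then $aw=wa$ if and only if $\phi=0$.
\item[(b)] If $\phi=0$, then $\ell_a=(\sigma+\zeta a)a^{-4}$ and $\ell_b=((1-z^2)x+yz+\zeta b)b^{-4}$.
\item[(c)] We have both $\phi=0$ and $\ell_a=-a^6$ if and only if
\begin{equation}\label{eq:branch}
\zeta=-\frac{\sin10\alpha}{\sin\alpha}\quad\text{and}\quad\sigma=\frac{\sin9\alpha}{\sin\alpha}.
\end{equation}
\end{itemize}
\end{lemma}

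\begin{proof}
The Cayley--Hamilton identity gives $b^{-1}(ba)^{-2}=(z^2-1)(y-b)-za$, as well as
\[a^2=xa-1,\quad b^2=yb-1,\quad aba=za+b-y,\quad bab=zb+a-x.\]
We obtain $w$ from $b^{-1}(ba)^{-2}$ by applying $u\mapsto b(aua)b$ twice. The rules above give
\[w=\phi b-\sigma-\psi a^{-1},\qquad\text{where }\psi=z(y^2-3-z^2\kappa).\]
This proves (a). Expanding also verifies the identities
\[z(\psi+x\sigma+\zeta)=\phi,\qquad (1-z^2)\phi=z^2(\sigma^2+x\sigma\zeta+\zeta^2-1).\]
When $\phi=0$, the first gives $w=\sigma a^{-2}+\zeta a^{-1}$. With the symmetry exchanging $a$ and $b$, this proves (b).

The equations \eqref{eq:branch} say that $\sigma+\zeta a=-a^{10}$. When they hold, $\sigma+\zeta a$ has norm one, and the second identity gives $\phi=0$. Now (c) follows from (b).
\end{proof}

The exterior of $E(Q)^{-1}(K)$ is obtained by gluing $E(K)$ to $-E(Q)$, with $m(K)=a$ and $\ell(K)=\ell_a^{\pm1}$. The sign is fixed by orientation conventions. Let $T$ be the trefoil for which \eqref{eq:torus} reads $\ell_a=-a^6$ under this gluing.

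\begin{theorem}\label{thm:mazur}
The knot $E(Q)^{-1}(T)$ is not homology concordant to any knot in $S^3$. Consequently, $Q(J)\not\sim T$ for every knot $J\subseteq S^3$.
\end{theorem}

\begin{proof}
Take $E'=E(T)$ and $S=E(Q)^{-1}$. We construct a path as in Theorem~\ref{thm:extension}, ending at a representation which kills the meridian $\ell_b$ but not the longitude $b$.

Begin with the standard arc, extended to be abelian on $S$. Along it $a=e^{i\alpha}$ and $b=e^{i\beta}$, with $\beta=6\alpha-\pi$. Let $D(\alpha)$ be the corresponding value of \eqref{eq:alex}. On $[\pi/6,3\pi/14]$ we have $D\geq1$. In particular, the arc starts at a simple bifurcation point of the first kind.

On $(3\pi/14,\pi/4)$, the functions $\sin\alpha$, $\sin\beta$ and $-\cos(\alpha+\beta)$ are positive with positive derivatives, and $D(\pi/4)=-3$. So the first zero $\alpha_1$ of $D$ lies in this interval and is simple. The arc is regular for $\pi/6<\alpha<\alpha_1$, and reaches a simple bifurcation point of the second kind at $\alpha_1$. There $z=2\cos(\alpha+\beta)=-1/(4\sin\alpha\sin\beta)$. Both sines exceed $1/2$, so $-1<z<0$. By Lemma~\ref{lem:trace}(c), this point satisfies \eqref{eq:branch}.

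Next we find the new branch. The function $\zeta(z)$ has negative derivative on $(-1,0)$, and maps this interval onto $(-\infty,1)$. For $\alpha\in[\pi/5,\alpha_1]$ we have $\sin10\alpha\geq0$. So on this interval the equations \eqref{eq:branch}, with $x=2\cos\alpha$, determine $z\in(-1,0)$ and then $y$ as smooth functions of $\alpha$. At $\alpha=\pi/5$ we have $\zeta=0$ and $\sigma=-1$, and hence
\begin{equation}\label{eq:end}
x=\frac{1+\sqrt5}2,\qquad z=\frac{1-\sqrt5}2,\qquad y=0,\qquad\kappa=-1.
\end{equation}

Suppose that $\kappa=0$ at some $\alpha\in[\pi/5,\alpha_1)$. This gives a commuting pair with $\phi=0$ and $b=\ell_a=-a^6$. Then $D(\alpha)=0$, contrary to the choice of $\alpha_1$. So $\kappa<0$ on $[\pi/5,\alpha_1)$.

We thus obtain non-abelian representations of $\pi_1(S)$ with $\ell_a=-a^6$. If we take $a=e^{i\alpha}$ and $b\in\CC+\R_{\geq0}j$, they vary continuously and tend to the abelian one at $\alpha_1$. Gluing them to the standard arc of $T$ gives the second part of our path, along which $\alpha$ decreases from $\alpha_1$ to $\pi/5$.

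We check that these representations are regular. They are non-central on both tori, since $a$ and $b$ do not commute. Consider a first-order deformation. It preserves $\ell_a=-a^6$, since $H^1(E')$ is spanned by the tangent to the standard arc. The identities in the proof of Lemma~\ref{lem:trace} are algebraic and $1,a,b$ are linearly independent, so it also preserves $\phi=0$ and \eqref{eq:branch}.

If the deformation fixes $\alpha$, it therefore fixes $x$, $y$ and $z$. These traces are local coordinates on conjugacy classes of non-commuting pairs, so its class vanishes in both $H^1(S)$ and $H^1(E')$. By the Mayer--Vietoris sequence, such classes form a space of dimension $h^0(\Theta')=1$. Thus $h^1(E)=2$, and (R2) holds.

At the end of the path, \eqref{eq:end} gives $b^2=-1$, and Lemma~\ref{lem:trace}(b) gives $\ell_b=(1-z^2)x=1$. If $E(Q)^{-1}(T)\sim J$, then by Theorem~\ref{thm:extension} the group of $J$ has a representation which is trivial on the meridian and nontrivial on the longitude. This is impossible for $J\subseteq S^3$, whose group is normally generated by the meridian.

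Finally, if $Q(J)\sim T$, then $J\sim E(Q)^{-1}(Q(J))\sim E(Q)^{-1}(T)$ by Theorem~\ref{thm:DR}.
\end{proof}

The next deduction is the one used in \cite[Proposition 3.10]{DR} and \cite{Lev}.

\begin{corollary}\label{cor:akbulut}
There is a pattern $P$ of strong winding number one such that for no knot $K\subseteq S^3$ does $P(K)$ bound a locally flat disk in a topological integer homology ball.
\end{corollary}

\begin{proof}
Compose $Q$ with a connected sum operator so that $P(K)=Q(K)\#-T$. Patterns of strong winding number one are closed under composition \cite{DR}, and a disk as in the statement would give $Q(K)\sim T$.
\end{proof}

\begin{corollary}
The inclusions $\Ctop\supseteq Q(\Ctop)\supseteq Q^2(\Ctop)\supseteq\cdots$ are all strict, and the knots $Q^k(T)$, $k\geq0$, are distinct in $\Ctop$. The group $\Shattop$ is non-abelian, as is its image in the permutations of $\Chattop$.
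\end{corollary}

\begin{proof}
Since $Q$ is injective and misses $T$, the class $Q^k(T)$ lies in $Q^k(\Ctop)$ but not in $Q^{k+1}(\Ctop)$. The two composites of $Q$ with connected sum with $T$ send $U$ to the distinct classes $Q(T)$ and $T$.
\end{proof}

\subsection{A bijective operator}
Baker and Motegi \cite[Section 3]{BM} exhibit a link $k\cup c$ of linking number one with the following properties.
\begin{enumerate}
\item The component $c$ is unknotted, and $k$ is the $(-5,3,-3)$ pretzel knot, which is ribbon.
\item Zero surgery on both components gives $S^3$, and the surgery dual of $c$ is again $k$, as an unoriented knot.
\item $\Delta_{k\cup c}(t_1,t_2)=1-(t_1-2+t_1^{-1})(t_2+t_2^{-1})$.
\end{enumerate}
They also note, as a consequence of (2) and a theorem of Gabai, that $k$ becomes isotopic to $S^1\times\{\mathrm{pt}\}\subseteq S^1\times S^2$ after zero surgery on $c$. Let $P$ be the pattern given by $k$ in the exterior $V$ of $c$.

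\begin{theorem}\label{thm:bijective}
The pattern $P$ has strong winding number one and is bijective on $\Ctop$. The knot $P(U)$ is slice, but $P(T_3)\not\sim T_3$. In particular, $P$ does not act on $\Ctop$ as a connected sum.
\end{theorem}

\begin{proof}
Filling $E(P)$ along the meridian of $V$ gives a solid torus, in which the meridian of $P$ is nullhomologous and hence nullhomotopic. So the meridian of $P$ lies in the normal closure in $\pi_1(E(P))$ of the meridian of $V$. By \cite[Theorem 3.4 and Corollary 3.7]{DR}, a winding number one pattern with this property has strong winding number one and is bijective on $\Ctop$.

Extend the standard arc of $T_3$ over $S=E(P)$. By (3), along this arc
\[D(\alpha)=1+8\sin^2\alpha\cos12\alpha.\]
This function is at least $1$ on $[\pi/6,5\pi/24]$, has negative derivative on $(5\pi/24,\pi/4)$, and equals $-3$ at $\pi/4$. So the arc runs from a simple bifurcation point of the first kind, through regular representations, to one of the second kind. At the latter, $\beta=6\alpha-\pi$ lies in $(\pi/4,\pi/2)$.

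Continue a short distance along the new branch of Lemma~\ref{lem:bif}. This gives a path as in Theorem~\ref{thm:extension}. The new branch is transverse to the line $\beta=6\alpha-\pi$, so at the end of the path $\ell\neq-m^6$ and $\ell\neq1$. No representation of the group of $T_3$ has this property. Hence $P(T_3)\not\sim T_3$.

If $P$ acted as connected sum with $J$, then $J$ would be concordant to the slice knot $P(U)=k$, and $P$ would fix $T_3$.
\end{proof}

\begin{corollary}\label{cor:AK}
There are two knots in $S^3$ whose zero surgeries are orientation-preservingly diffeomorphic, and which are not topologically concordant, however they are oriented.
\end{corollary}

\begin{proof}
We use the usual construction for such patterns (compare \cite{BM,MP}). By (2), zero surgery on $P\subseteq V$ gives the exterior of $k$, and the meridian and longitude of $V$ become those of $k$, up to sign. So zero surgery on $P(T_3)$ is the union of $E(T_3)$ and $E(k)$, glued meridian to meridian and longitude to longitude. This is also zero surgery on $T_3\#k$, for a suitable orientation of $k$. The latter knot is concordant to the reversible knot $T_3$, so the result follows from Theorem~\ref{thm:bijective}.
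\end{proof}

\section{Topological concordance to knots in $S^3$}\label{sec:S3}

Theorem~\ref{thm:mazur} already shows that $\Psi$ is not surjective. To measure its cokernel we use cores of surgeries on torus knots, as was done in the smooth category in \cite{HLL,Zhou}. We need one further property of knots in $S^3$.

\begin{lemma}\label{lem:small}
For a knot $J\subseteq S^3$, every representation with $m$ sufficiently close to $1$ is abelian.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_k$ be Wirtinger generators. They are conjugate to $m$, so their images are all close to $1$. At the trivial representation, the relations linearize to $x_i=x_{i+1}$. By the implicit function theorem, the nearby representations lie in a 3--dimensional submanifold of $G^k$. This submanifold contains the diagonal near the identity, and so agrees with it there.
\end{proof}

For odd $n\geq3$, let $K_n$ be the knot with exterior $E(T_n)$, longitude $\ell(T_n)$, and meridian $m(T_n)\ell(T_n)^{-1}$. It is the core of a $\pm1$ surgery on $T_n$; for example, $K_3$ lies in the Poincar\'e sphere. Its Alexander polynomial is that of $T_n$. By \eqref{eq:torus}, every representation of the group of $K_n$ satisfies
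\begin{equation}\label{eq:core}
\ell=1\quad\text{or}\quad\ell^{2n-1}=-m^{-2n}.
\end{equation}
Along the standard arc, the meridian of $K_n$ is $e^{i\alpha'}$, with $\alpha'=\pi-(2n-1)\alpha$. So as the arc leaves the abelian representation, $\alpha'$ decreases from $\pi/2n$ to $0$.

\begin{theorem}\label{thm:rank}
No nontrivial integer linear combination of $K_3,K_5,K_7,\dots$ is homology concordant to a knot in $S^3$.
\end{theorem}

\begin{proof}
Suppose that such a combination is homology concordant to $J\subseteq S^3$. Let $n$ be the largest index which appears. We may assume that its coefficient $c$ is positive. Then
\[K_n\# L\sim J\#(c-1)(-K_n),\]
where $L$ is a combination of the $K_q$ with $q<n$. Call the knot on the right $J'$.

Let $S$ be the generalized satellite operator given by connected sum with $L$, so that $\Delta_S(t_1,t_2)=\Delta_L(t_1)$. By the choice of $n$, we have $\Delta_L(e^{2i\alpha'})\neq0$ for $0\leq\alpha'\leq\pi/2n$. The standard arc, extended over $S$, therefore starts at a simple bifurcation point of the first kind for $K_n\#L$, and is regular for $0<\alpha'<\pi/2n$. By Theorem~\ref{thm:extension}, for every such $\alpha'$ the group of $J'$ has a representation with
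\[m=e^{i\alpha'}\quad\text{and}\quad\ell^{2n-1}=-m^{-2n}.\]

The longitude of $J'$ is the product of the longitudes of its summands, all of which commute with $m$ and so lie in $U(1)$. For small $\alpha'$, the longitude of $J$ is trivial by Lemma~\ref{lem:small}. Each summand $-K_n$ satisfies \eqref{eq:core} with $\ell$ inverted. Hence $\ell^{2n-1}=(-m^{2n})^j$ for some $0\leq j<c$, and so
\[(-m^{2n})^{j+1}=1.\]
These equations have only finitely many solutions in $U(1)$, whereas $\alpha'$ ranges over an interval. This is a contradiction.
\end{proof}

This completes the proof of the main theorem. Since every homology sphere bounds a contractible topological 4--manifold \cite[Corollary 9.3C]{FQ}, each $K_n$ lies in a manifold joined to $S^3$ by a simply connected homology cobordism. Each $K_n$ is therefore a counterexample to \cite[Conjecture 4.2]{DR} in the topological category.

\end{document}
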